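# Simulating Local Algorithms with Sublogarithmic Awake Complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

In the sleeping model of distributed computing, a node pays only for the rounds in which it is awake. With unbounded messages, every graph problem can be solved with $O(\log n)$ awake rounds per node, and global problems such as broadcast need that many. For local problems, sublogarithmic bounds have been known only for specific problems, for a restricted class of greedy problems, and for special graph classes. We show that on every graph, *every* $\mathrm{poly}(\log n)$-round LOCAL algorithm can be simulated, with high probability, so that each node is awake for only
$$2^{O(\sqrt{\log\log n}\,\cdot\,\log\log\log n)}=(\log n)^{o(1)}$$
rounds. For a general $T$-round algorithm the bound grows by a factor of $\log T$. Two consequences follow.

- Every problem of polylogarithmic locality in the sequential SLOCAL model has worst-case awake complexity $(\log n)^{o(1)}$.
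- After a single preprocessing of the same cost, each further $T$-round algorithm can be run with $O(1)$ awake rounds and $O(T\log^3 n)$ rounds in total.

## 1 Introduction and Related Work

### 1.1 The Sleeping Model

A battery-powered device spends almost as much energy on listening as on transmitting, so it saves energy mainly by switching off. The sleeping model of Chatterjee, Gmyr and Pandurangan [CGP20] measures this cost.

**The model.** The network is an undirected graph $G=(V,E)$ with at most $n$ nodes. The nodes know $n$ and have unique $O(\log n)$-bit identifiers and private randomness. As in the LOCAL model, rounds are synchronous, and message size and local computation are unbounded. All nodes start awake, and an awake node may go to sleep until a round of its choice. A message crosses an edge only if both endpoints are awake in the round in which it is sent. There are two complexity measures:

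- the *awake complexity* is the maximum, over all nodes, of the number of rounds in which the node is awake;
- the *round complexity* counts all rounds.

We write w.h.p. for probability at least $1-n^{-c}$, where the constant $c$ can be chosen freely.

### 1.2 Local Problems and the Sleeping Model

Barenboim and Maimon [BM21] showed that the whole graph can be collected with $O(\log n)$ awake rounds, so this bound holds for every problem. It is tight for broadcast and for minimum spanning tree [CDH+18, AMP24].

Better bounds are known for some local problems. Maximal independent set (MIS) and $(\Delta+1)$-coloring can be solved with $O(\log\log n)$ awake rounds [DMP23, GP23, DFRZ24]. Ji, Pai and Pemmaraju [JPP26] obtain an expected $O(\log\Delta)$-approximation of minimum dominating set with about $\log\Delta$ awake rounds. Here $\Delta$ is the maximum degree.

**Generic results.** The two results closest to ours each cover a class of problems or of graphs.

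Balliu, Fraigniaud, Olivetti and Rabie [BFOR24] solve every problem in the greedy class O-LOCAL deterministically, with $O(\sqrt{\log n}\cdot\log^* n)$ awake rounds and $\mathrm{poly}(n)$ rounds. As they point out, this class does not contain distance-2 coloring.

Chang, Dani and Hayes [CDH24] simulate any $(t\log^* n)$-round LOCAL algorithm with $O(\log t\cdot\log^* n)$ awake rounds, provided that the graph has uniformly bounded independence.

On general graphs, the known methods for energy-efficient simulation and breadth-first search [CDHP20, DH22, GT24] lose at least polylogarithmic factors. They are designed for small messages, where some problems need polynomially many awake rounds [DPR26]. This leaves a basic question.

> **Question:** *Can every problem that has a $\mathrm{poly}(\log n)$-round LOCAL algorithm be solved on general graphs with $o(\log n)$ awake complexity?*

To our knowledge, no such bound was known even for the task in which every node learns its neighborhood of radius $\log n$.

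### 1.3 Our Contribution

We answer the question affirmatively. Throughout, logarithms are in base 2 and $L=\log\log n$.

**Simulation.** Our main result concerns the collection of neighborhoods, which is the hardest task that $T$ rounds of LOCAL can solve.

**Theorem 1.1.** *For every $T\ge2$ there is a randomized algorithm in the sleeping model after which, w.h.p., every node knows its radius-$T$ neighborhood, including all inputs. W.h.p. its awake complexity is*
$$\log T\cdot 2^{O(\sqrt L\,\log L)}=\log T\cdot(\log n)^{o(1)},$$
*and its round complexity is $T^{O(1)}\cdot2^{O(L^{3/2})}$. Hence every $T$-round LOCAL algorithm can be simulated within these bounds.*

The awake complexity is $o(\log n)$ for all $T\le 2^{(\log n)^{1-\varepsilon}}$, where $\varepsilon>0$ is any constant. Here are some special cases.

**Corollary 1.2.** *The following can be computed w.h.p. with $(\log n)^{o(1)}$ awake rounds and $2^{O(L^{3/2})}$ rounds, for every $r\le\mathrm{poly}(\log n)$:*

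1. *a solution of any problem of SLOCAL locality $r$, such as an MIS or a greedy coloring of the power graph $G^r$;*
2. *a network decomposition of $G^r$ with $O(\log n)$ colors and weak diameter $O(\log n)$;*
3. *an exact breadth-first forest of depth $r$ from any set of sources;*
4. *a $\Delta$-coloring, if $\Delta\ge3$ and $G$ has no clique on $\Delta+1$ nodes.*

**Repeated executions.** On a fixed network the cost is paid only once.

**Theorem 1.3.** *For every $T\ge2$ there is a preprocessing algorithm with the complexities of Theorem 1.1 after which, w.h.p., every $T$-round LOCAL algorithm on $G$, with arbitrary new inputs, can be simulated with $O(1)$ awake rounds and $O(T\log^3n)$ rounds.*

For polylogarithmic $T$, the round complexity of Theorem 1.1 is quasi-polylogarithmic, and its awake complexity is larger than the bound known for MIS. We do not know whether either loss is necessary.

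**Open Problem.** *Can every $\mathrm{poly}(\log n)$-round LOCAL algorithm be simulated with $\mathrm{poly}(\log\log n)$ awake rounds and $\mathrm{poly}(\log n)$ rounds?*

## 2 Overview of Our Techniques

The members of a connected cluster with a known spanning tree can share all their data using $O(1)$ awake rounds each. We therefore look for clusters with small overlap that carry information over distance $T$.

A standard neighborhood cover [AP90] puts every ball inside one cluster, but its overlap is already $\Theta(\log n)$. We ask for less: nodes at distance at most $t$ should be joined by a short *chain* of clusters. We increase $t$ by a factor $g\approx2^{\sqrt L}$ at a time, and use the current clusters to build the next ones.

### 2.1 Merging Clusters through Sampled Relays

Call a path of length at most $gt$ a *link*. If two links join the same pair of clusters, we may discard one of them. Its endpoints then communicate through the two clusters and the remaining link.

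We grow clusters for $O(\log n)$ steps, and in each step every cluster stops with probability $1/2$. A node that is close to many growing clusters is then close to one that continues. This is why few links should remain near any node.

A node cannot afford to be awake in all these steps, so it relays only at a randomly chosen time. We show that this suffices. If many clusters approach a node along disjoint paths, one of the paths is awake at the right time. Otherwise the paths have a small separator, and we continue the count from there (Section 4).

### 2.2 Slowing Down the Growth

Suppose every ball of radius $R$ meets at most $N$ links. If $R$ exceeds the length of a link by a factor of about $\log N$, a local random partition covers each link with constant probability. The first step does not get this far, so we need to improve the ratio between $R$ and $\log N$.

We activate whole radius-$R$ neighborhoods of links as relays, at a rate of about $1/N$. Each node then serves few relays. Yet two relays can talk over distance $2R$, because it is enough that their neighborhoods touch. This gives a bound of $N\cdot\mathrm{poly}(\log n)$ at radius $3R/2$.

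The bound counts only the links whose clusters grew at least as long as the clusters near the center of the ball. We therefore split the links into *bands* according to this time, and recurse on each band. A rounding argument (Section 3) puts every node in only $O(L^2)$ bands. After $O(\log g)$ levels of recursion the growth is slow enough (Section 5).

### 2.3 The General Algorithm

> **One stage**, from distance $t$ to distance $gt$.
>
> (A) Treat the current clusters as nodes, merge them, and keep one link per pair of merged clusters.
>
> (B) Repeat $O(\log g)$ times: thin each family of links and split it into bands.
>
> (C) Cover the remaining links by random partitions.

Step (A) multiplies the overlap by $O(L^2)$. Steps (B) and (C) form their clusters directly in $G$, so they only *add* $L^{O(\log g)}$ to the overlap. For polylogarithmic $T$ there are $O(L/\log g)$ stages, and our choice of $g$ balances the two costs.

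### 2.4 Related Constructions

Growing randomly surviving clusters is the method of Baswana and Sen [BS07]. Biswas, Dory, Ghaffari, Mitrović and Nazari [BDG+21] alternate such growth with contraction, keeping one edge per pair of clusters. Step (A) has this form, with links in place of edges. Building each scale of clusters with the help of the previous scale is used for low-energy search in [DH22, GT24].

Running a spanner construction on randomly sampled nodes appears in [DK11]. Counting nodes that are highest on a path to them is the idea behind weak coloring numbers, which yield neighborhood covers in [GKS17]. We also use exponential start time clustering [MPX13, MPVX15] and graph shattering [Bec91, BEPS16].

## 3 Covers, Links and Attachments

Sections 3 to 5 describe a random construction, and Section 6 implements it. We assume that $n$ is sufficiently large. For a large constant $c_0$, set
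$$k=\lceil c_0\log n\rceil,\qquad b=\lceil\log(k+1)\rceil,\qquad g=2^{\lceil\sqrt L\rceil},\qquad h=\lceil L\rceil .$$
Note that $b=O(L)$ and $L\le g$. We write $B_H(v,\rho)$ for the ball of radius $\rho$ around $v$ in a graph $H$.

**Definition 3.1 (Cover).** A *cluster* is a set of nodes that induces a connected subgraph. Its diameter is the diameter of that subgraph. A *cover* is any collection of clusters. Its *overlap* is the maximum number of clusters that contain one node, and its *diameter* is the maximum diameter of a cluster. A *hop* is a move along an edge of $G$ or between two nodes of a cluster. A cover has *range* $t$ if any two nodes at distance at most $t$ in $G$ are joined by at most $h$ hops.

The empty cover has range 1. Until the end of Section 5, fix a cover $\mathcal C$ of range $t\le\mathrm{poly}(\log n)$, overlap $a<n$ and diameter $D$. Set
$$\ell=gt,\qquad R_0=8(b+1)\ell .$$

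**Definition 3.2 (Links).** A *link* is a path in $G$ of length at most $\ell$. For a family $\mathcal L$ of links, $H(\mathcal L)$ is the graph formed by their nodes and edges. The family is *$(R,N)$-sparse* if every ball of radius $R$ in $H(\mathcal L)$ meets at most $N$ links of $\mathcal L$.

A link is *represented* by another link through a cover if their endpoints can be named $u,u'$ and $v,v'$, respectively, so that $u,v$ share a cluster and $u',v'$ share a cluster.

We use the following known partition.

**Lemma 3.3** ([MPVX15, Lemmas 2.1 and 2.2]). *Let every node $z$ of a graph draw an independent exponential variable $\delta_z$ of mean $\Lambda>1$, and assign each node $y$ to the $z$ that minimizes $d(y,z)-\delta_z$. The parts are clusters of radius at most $\max_z\delta_z$. A ball of radius $\rho$ meets $j$ or more parts with probability at most $(1-e^{-2\rho/\Lambda})^{j-1}$.*

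In particular, w.h.p. all parts have diameter $O(\Lambda\log n)$, and every ball of radius $\Lambda$ meets at most $k$ parts.

Both of our growth processes give each node a level, and we then connect every node to a nearby node of high level. Choosing the highest node in a fixed radius could force one node to serve $k$ different targets. The next lemma avoids this by allowing some slack in the radius.

**Lemma 3.4 (Attachments).** *Let $H$ be a graph with levels $\mathrm{lev}:V(H)\to\{0,\dots,k\}$, and let $\rho,w$ be positive integers. Each node $v$ can be given a threshold $\theta(v)$, a target $\tau(v)$, a shortest path $P(v)$ from $v$ to $\tau(v)$, and a set $\Theta(v)$ of at most $(\rho/w+3b+6)(b+1)$ integers, such that:*

*(a) every node of $B_H(v,\rho)$ has level at most $\theta(v)$;*

*(b) $\tau(v)$ is the nearest node of level at least $\theta(v)$, with ties broken by identifier, and $d(v,\tau(v))\le\rho+3(b+1)w$;*

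*(c) if $y\in P(v)$ or $d(v,y)\le w$, then $\theta(v)\in\Theta(y)$;*

*(d) the paths $P(v)$ through a node $y$ have at most $|\Theta(y)|$ distinct targets.*

*Moreover, $\theta(v)$, $\tau(v)$ and $P(v)$ depend only on $B_H(v,\rho+3(b+2)w)$.*

*Proof.* For $0\le i\le k$, let the *valuation* of $i$ be the largest $s\le b$ such that $2^s$ divides $i$. Fix $v$. For $0\le m\le b+2$, let $\lambda_m$ be the maximum level in $B_H(v,\rho+3mw)$. For $0\le m\le b+1$, let $\nu_m$ be the maximum valuation in the interval $[\lambda_m,\lambda_{m+1}]$.

The $b+2$ numbers $\nu_m$ lie in $\{0,\dots,b\}$, so $\nu_{m+1}\le\nu_m$ for some $m\le b$. Take the first such $m$, put $\nu=\nu_m$, and let $\theta=\theta(v)$ be the smallest element of $[\lambda_m,\lambda_{m+1}]$ of valuation $\nu$. Define $\tau=\tau(v)$ as in (b). Then (a) and (b) hold because $\lambda_0\le\theta\le\lambda_{m+1}$.

We claim that $\lambda_{m+2}<\theta+2^\nu$. This is clear if $\theta+2^\nu>k$. Otherwise $\theta+2^\nu$ has valuation greater than $\nu$, so it does not lie in $[\lambda_m,\lambda_{m+2}]$, and the claim follows. Consequently,
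$$\theta=2^\nu\lfloor\mu/2^\nu\rfloor\qquad\text{for every integer }\mu\in[\theta,\lambda_{m+2}].\tag{1}$$

Let $\mu_j(y)$ be the maximum level in $B_H(y,jw)$, and define
$$\Theta(y)=\{\,2^s\lfloor\mu_j(y)/2^s\rfloor\;:\;0\le s\le b,\ \ 0\le j\le\rho/w+3b+5\,\}.$$
Let $y$ be as in (c), so that $d(v,y)+d(y,\tau)\le d(v,\tau)+2w$. The index $j=\lceil d(y,\tau)/w\rceil$ is in the allowed range. The ball $B_H(y,jw)$ contains $\tau$, and it lies within distance $d(v,\tau)+3w\le\rho+3(m+2)w$ of $v$. Hence $\mu_j(y)\in[\theta,\lambda_{m+2}]$, and (1) gives (c).

Finally, if $y\in P(v)$, then $\tau(v)$ is also the nearest node to $y$ of level at least $\theta(v)$, under the same tie-breaking. So $\tau(v)$ is determined by $y$ and $\theta(v)$, which gives (d). ∎

## 4 Merging the Current Clusters

In this section we replace the links between all pairs at distance at most $\ell$ by a sparse family.

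Let $\hat G$ be obtained from $G$ by adding, for each cluster of $\mathcal C$, a node adjacent to all its members. The identifier of this node is the list of its members. The graph $\hat G$ has at most $n^2$ nodes, and a hop has length at most 2 in it. Set
$$\rho=2(8b+9)gh,\qquad r=(3b+5)\rho,\qquad K=kr .$$
Then $r=g^{O(1)}\le k$.

### 4.1 Algorithm

1. Each node $z$ of $\hat G$ independently draws a uniform *color* $\chi(z)\in\{1,\dots,K\}$ and a *lifetime* with $\Pr[\mathrm{life}(z)\ge j]=2^{-j}$ for integers $j\ge0$. W.h.p. all lifetimes are below $k$. One node is *better* than another if its pair (lifetime, identifier) is lexicographically larger.

2. Process the nodes by increasing color. Node $y$ takes the best node $z$ among $y$ itself and the nodes forwarded by its neighbors of smaller color. It *forwards* $z$ if $\chi(y)\le r\cdot\mathrm{life}(z)$, and otherwise it forwards nothing.

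3. The *leader* of $y$ is the best among $y$ and the nodes forwarded by its neighbors. The *level* of $y$ is the lifetime of its leader. Let $Q_z$ be the set of nodes that forward $z$ or have leader $z$.

4. Apply Lemma 3.4 to $\hat G$ with these levels, the above $\rho$, and $w=\rho$. The *label* of $v\in V$ is the leader of $\tau(v)$. Let $\hat U_z$ be the union of $Q_z$ and the paths $P(v)$ of all $v$ with label $z$. Obtain $U_z\subseteq V$ from $\hat U_z$ by replacing each cluster node with its members. Let $\mathcal U$ consist of the nonempty sets $U_z$.

5. Fix a shortest path for each pair of distinct nodes at distance at most $\ell$ in $G$. Call these the *initial links*. For each unordered pair of endpoint labels that occurs, keep one initial link. Let $\mathcal L_0$ be the family of kept links.

### 4.2 Analysis

Say that $z$ *reaches $y$ by time $s$* if $y=z$, or if $\hat G$ has a walk $z=z_0,\dots,z_m=y$ with $\chi(z_0)<\dots<\chi(z_{m-1})\le s$.

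**Lemma 4.1.** *The leader of $y$ is the best node $z$ that reaches $y$ by time $r\cdot\mathrm{life}(z)$. Every nonempty $Q_z$ is a cluster of $\hat G$ of radius at most $K$, and every node is in at most two of these clusters.*

*Proof.* Suppose that a node forwards $z$. Tracing Step 2 backwards gives a path to it from $z$, with increasing colors bounded by $r\cdot\mathrm{life}(z)$, all of whose nodes forward $z$. A node with leader $z$ is either $z$ or a neighbor of a node that forwards $z$. This proves the claims about $Q_z$, and it shows that the leader of $y$ reaches $y$ in time.

Conversely, suppose that $z$ reaches $y$ by time $r\cdot\mathrm{life}(z)$ along $z_0,\dots,z_m$. Any node at least as good as $z$ has lifetime at least $\mathrm{life}(z)$. So, by induction on $i$, each $z_i$ with $i<m$ forwards a node at least as good as $z$. Hence the leader of $y$ is at least as good as $z$. ∎

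The next lemma shows that one random color per node is enough. Let $\sigma=2kK^r$.

**Lemma 4.2.** *W.h.p. the following holds for every node $x$ of $\hat G$ and every $j$ with $\mathrm{lev}(x)\le j<k$. There are node sets $X\not\ni x$ and $Y$, with $|X|\le\sigma r$ and $|Y|\le\sigma$, such that if a node $z\notin Y$ of lifetime at least $j$ reaches $y$ by time $jr$, then every path of length at most $r$ from $x$ to $y$ meets $X$.*

*Proof.* Fix $x$ and $j<k$, and condition on the set of nodes of lifetime at least $j$. We reveal the remaining randomness gradually. Initially all colors are hidden and $X=Y=\emptyset$.

Process the nodes $z$ of lifetime at least $j$ one at a time. For the current $z$, repeatedly take a node $y$, not yet examined for $z$, which the revealed colors show to be reached by $z$ by time $jr$. There are two cases.

- Suppose there is a path $x=y_0,y_1,\dots,y_m=y$ with $0\le m\le r$ such that the colors of $y_1,\dots,y_m$ are all hidden. Then perform a *test*. Reveal these colors and whether $\mathrm{life}(z)>j$. Add $y_1,\dots,y_m$ to $X$, add $z$ to $Y$, and move on to the next $z$.
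- Otherwise, reveal $\chi(y)$ if it is hidden, and continue with $z$.

The color of $x$ is never revealed, since $y=x$ always leads to a test with $m=0$.

A test *succeeds* if $\mathrm{life}(z)>j$ and $\chi(y_i)=jr+m+1-i$ for $1\le i\le m$. In that case $z$ reaches $x$ by time $(j+1)r$, so $\mathrm{lev}(x)>j$ by Lemma 4.1. Given the past, each test succeeds with probability at least $K^{-r}/2$. Thus the probability that $\sigma$ tests are made and the first $\sigma$ all fail is at most $e^{-k}$. By a union bound over $x$ and $j$, w.h.p. fewer than $\sigma$ tests are made whenever $\mathrm{lev}(x)\le j$. This gives the bounds on $|X|$ and $|Y|$.

Now let $z\notin Y$ have lifetime at least $j$ and reach $y$ by time $jr$. The search for $z$ ran to completion. By induction along the walk from $z$ to $y$, the node $y$ was examined, so $y\ne x$ and $\chi(y)$ has been revealed.

Take a path of length at most $r$ from $x$ to $y$. Let $y'$ be its first node whose color is revealed by the end of the whole process. Suppose $\chi(y')$ was revealed outside a test. Just before that moment, all colors on the part of the path up to $y'$ were hidden, so a test would have been performed instead. This is a contradiction, and hence $y'\in X$. ∎

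Call $y$ *visible from $x$* if some path of length at most $r$ from $x$ to $y$ has no node of level greater than $\mathrm{lev}(y)$.

**Corollary 4.3.** *W.h.p., for every $x$, the nodes visible from $x$ have at most $M=k(2\sigma r)^r$ distinct leaders.*

*Proof.* Fix $j<k$. For $d\le r$, consider the level-$j$ nodes that are joined to $x$ by a path of length at most $d$ on which all levels are at most $j$. Let $F(d)$ be the maximum, over $x$, of the number of their distinct leaders. Then $F(0)\le1$.

The leader of such a node $y$ has lifetime $j$ and reaches $y$ by time $jr$. By Lemma 4.2, either this leader is in $Y$, or the path meets some $x'\in X$. In the second case the rest of the path, from $x'$ to $y$, has length at most $d-1$. So $F(d)\le\sigma+\sigma rF(d-1)$, which gives $F(r)\le(2\sigma r)^r$. Summing over $j$ proves the claim. ∎

**Theorem 4.4.** *W.h.p., $\mathcal U$ is a cover of overlap $O((a+1)L^2)$ and diameter $O(K(D+1))$. Every initial link is represented through $\mathcal U$ by a link of $\mathcal L_0$. The family $\mathcal L_0$ is $(R_0,N_0)$-sparse, where $N_0=M^2$ and $\log N_0=g^{O(1)}$.*

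*Proof.* If $v$ has label $z$, then $P(v)$ ends in $Q_z$. So a nonempty $\hat U_z$ is connected and has radius at most $K+r$. It follows that $U_z$ is a cluster of the stated diameter.

By Lemmas 4.1 and 3.4(d), a node of $\hat G$ is in $O(b^2)$ sets $\hat U_z$. A node of $G$ enters $U_z$ either itself or through one of its at most $a$ clusters. This bounds the overlap. Representation holds because every $v$ with label $z$ is in $U_z$.

For sparsity, fix $x\in V$, and let $v$ be an endpoint of a link that meets $B_G(x,R_0)$. Then $d_G(x,v)\le R_0+\ell=(8b+9)gt$. Since $\mathcal C$ has range $t$, we get $d_{\hat G}(x,v)\le\rho$.

Follow a shortest path in $\hat G$ from $x$ to $v$, and then follow $P(v)$. By Lemma 3.4(a) and (b), this walk has length at most $r$, and no level on it exceeds $\mathrm{lev}(\tau(v))$. So $\tau(v)$ is visible from $x$, and at most $M$ labels occur among such endpoints. At most $M^2$ kept links therefore meet the ball. Finally, $\log M=O(r^2\log K)=g^{O(1)}$. ∎

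## 5 Thinning a Sparse Family

Let $\mathcal L$ be an $(R,N)$-sparse family of initial links, with $R\ge R_0$. Let $H=H(\mathcal L)$ and $S=(\ell+1)N$. Distances in Sections 5.1 to 5.4 are measured in $H$. A ball of radius $R$ has at most $S$ nodes, so a ball of radius $iR$ has at most $S^i$ nodes.

### 5.1 Handling Rare Failures

Some of our random choices fail locally with probability $1/\mathrm{poly}(S)$. We cover the affected links separately.

Call a random set $Z\subseteq V(H)$ *rare* if, for every $y$, the event $y\in Z$ has probability at most $S^{-32}$ and is determined by independent random choices made at the nodes of $B_H(y,7R)$.

Given $Z$, choose any maximal set $W\subseteq Z$ with pairwise distances greater than $14R$. Assign each node within distance $14R$ of $W$ to the nearest node of $W$, with ties broken by identifier. This gives disjoint connected *cells* of radius at most $14R$, which together contain $Z$. The *patches* of $Z$ are the connected components of the subgraph of $H$ induced by the union of the cells. Patches are disjoint, and every link contained in $Z$ lies in one patch.

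**Lemma 5.1.** *If $Z$ is rare, then w.h.p. every patch has fewer than $k$ cells, and hence diameter $O(kR)$.*

*Proof.* Centers of adjacent cells are within distance $29R$. So a patch with $k$ or more cells yields $k$ nodes of $Z$ that are pairwise more than $14R$ apart and form a connected set in the power graph $H^{29R}$. This graph has maximum degree at most $S^{29}$, so it has at most $n(4S^{29})^k$ connected sets of size $k$. For nodes that are pairwise more than $14R$ apart, the events of belonging to $Z$ are independent. The failure probability is therefore at most $n(4S^{29}S^{-32})^k\le n2^{-k}$. ∎

### 5.2 Algorithm

Set
$$R'=\lceil3R/2\rceil,\qquad q=\frac1{2kN},\qquad c=\lceil37\log S\rceil .$$
The *territory* of a link is the set of nodes within distance $R$ of it. Every node is in at most $N$ territories.

1. For each link $e$ and each *step* $j\in\{1,\dots,k\}$, the endpoint of $e$ with the smaller identifier samples the pair $(e,j)$ independently with probability $q$. The territory of this pair is that of $e$.
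   - A sampled pair $(e,j)$ is *usable* if no node of its territory lies in the territories of more than $c$ sampled pairs with step at most $j$.
   - A node is *overloaded* if it lies in the territories of more than $c$ sampled pairs in total.
   - A link is *bad* if it is within distance $4R$ of an overloaded node, and *good* otherwise.

2. Every usable pair $(e,1)$ is a *relay* and founds its own *team*. Each team draws an independent lifetime, which is at least $j$ with probability $2^{-(j-1)}$ for integers $j\ge1$. W.h.p. all lifetimes are below $k$.

3. For $j=1,\dots,k-1$, do the following. A link *hears* team $A$ at step $j$ if its territory meets the territory of a step-$j$ relay of $A$. A usable pair $(e,j+1)$ becomes a relay if $e$ hears, at step $j$, a team of lifetime greater than $j$. It joins the first such team in a fixed order.

4. The *level* of a node $y$ is the largest $j$ such that $y$ lies on $e$ for some relay $(e,j)$, or 0 if there is no such relay. If the level is positive, $\mathrm{team}(y)$ is the team of one relay attaining it.

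5. Apply Lemma 3.4 to $H$ with $\rho=R'+\ell$ and $w=\lfloor R/(8(b+1))\rfloor$. If $\theta(v)\ge1$, the *label* of $v$ is $\mathrm{team}(\tau(v))$. For a team $A$, let $U_A$ be the union of the territories of its relays and the paths $P(v)$ of all $v$ with label $A$.

6. The *band* of a link with endpoints $u,u'$ is $\min(\theta(u),\theta(u'))$. Keep all good links of band 0. In each band $i\ge1$, keep one good link for each unordered pair of endpoint labels that occurs. Let $\mathcal L^{(i)}$ be the family of kept links of band $i$.

7. Output the families $\mathcal L^{(i)}$, the sets $U_A$, and the patches of the set $Z$ of nodes on bad links.

Since $R\ge8(b+1)\ell$, the parameters in Step 5 satisfy
$$w\ge\ell,\qquad\rho/w=O(b),\qquad\rho+3(b+1)w\le2R.\tag{2}$$

### 5.3 Analysis

**Overlap analysis.** We first bound the number of clusters and families that contain a node.

**Lemma 5.2.** *W.h.p. the output sets are clusters of diameter $O(kR)$, and their overlap is $O(\log S+L^2)$. Every link of $\mathcal L$ is kept, lies in a patch, or is represented by a kept link through these clusters. Every node belongs to $H(\mathcal L^{(i)})$ for $O(L^2)$ values of $i$.*

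*Proof.* After step 1, the territory of a relay meets that of a relay of the same team from the previous step. Each path $P(v)$ with label $A$ ends in a territory of $A$. So $U_A$ is a cluster of diameter $O(kR)$.

A node is in the territories of at most $c$ usable pairs. To see this, apply the definition of usability to one of these pairs with the largest step. By Lemma 3.4(d) and (2), the paths $P(v)$ put a node in $O(b^2)$ further clusters. The patches add at most one.

A node is overloaded with probability at most $(kNq)^c\le S^{-37}$. If $y\in Z$, then some node within distance $5R$ of $y$ is overloaded, so $\Pr[y\in Z]\le S^{-32}$. Whether a node is overloaded depends only on coins tossed within distance $R+\ell\le2R$ of it. Thus $Z$ is rare, and Lemma 5.1 applies.

Bad links lie in patches. A good link that is not kept has the same pair of labels as a kept link, and so is represented by it.

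Finally, if $y$ lies on a link, both endpoints are within distance $\ell\le w$ of $y$. By Lemma 3.4(c), the band of the link is in $\Theta(y)$. ∎

**Sparsity analysis.** Let $\mathcal N(x)$ be the set of links of $\mathcal L$ that meet $B_H(x,R')$.

**Lemma 5.3.** *W.h.p., for every node $x$ and every $1\le j<k$, at least one of the following holds.*

*(i) For some $e\in\mathcal N(x)$, the pair $(e,j+1)$ is sampled and $e$ hears, at step $j$, a team of lifetime greater than $j$.*

*(ii) There are a set $X_j$ of at most $2k/q$ links and a set $Y_j$ of at most $k$ teams such that, at step $j$, the links of $\mathcal N(x)\setminus X_j$ hear only teams in $Y_j$.*

*Proof.* Condition on the samples of steps at most $j$ and on the value $\min(\text{lifetime},j)$ of every team. This determines which teams each link hears at step $j$. Each of these teams has lifetime greater than $j$ independently with probability $1/2$. The samples of step $j+1$ are independent of all this.

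Start with $X_j=Y_j=\emptyset$ and scan $\mathcal N(x)$ in a fixed order. If the current link $e$ hears a team outside $Y_j$, choose one such team $A$, add $e$ to $X_j$, and reveal whether $(e,j+1)$ is sampled. If it is, add $A$ to $Y_j$ and reveal whether the lifetime of $A$ exceeds $j$. If it does, (i) holds and we stop.

Given the past, each addition to $X_j$ leads to (i) with probability $q/2$, and each addition to $Y_j$ leads to (i) with probability $1/2$. So the probability that either set exceeds its bound without (i) holding is at most $e^{-k}+2^{-k}$. A scanned link that was not added to $X_j$ hears only teams in $Y_j$. A union bound over $x$ and $j$ completes the proof. ∎

**Lemma 5.4.** *W.h.p. every family $\mathcal L^{(i)}$ is $(R',k^5N)$-sparse.*

*Proof.* Let $x$ lie on a link of $\mathcal L^{(i)}$. Balls in $H(\mathcal L^{(i)})$ are contained in the corresponding balls in $H$, so it suffices to bound $|\mathcal L^{(i)}\cap\mathcal N(x)|$. We use two facts.

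First, $B_H(x,R')$ is within distance $\rho$ of both endpoints of the link through $x$. By Lemma 3.4(a), all levels in this ball are at most $i$. Hence no pair $(e,j)$ with $e\in\mathcal N(x)$ and $j>i$ is a relay.

Second, the territory of each $e\in\mathcal N(x)$ lies in $B_H(x,4R)$. This ball has no overloaded node, since $x$ lies on a good link. Hence every sampled pair $(e,j)$ with $e\in\mathcal N(x)$ is usable.

*Case $i=0$.* By the two facts, no link of $\mathcal N(x)$ is sampled at step 1. If $|\mathcal N(x)|>k/q$, that event has probability at most $e^{-k}$. So w.h.p. $|\mathcal N(x)|\le k/q\le k^5N$ for all such $x$.

*Case $i\ge1$.* By the two facts, alternative (i) of Lemma 5.3 fails for every $j$ with $i\le j<k$. Let $X$ and $Y$ be the unions of the sets $X_j$ and $Y_j$ over these $j$.

Take $e\in(\mathcal L^{(i)}\cap\mathcal N(x))\setminus X$ and an endpoint $u$ of $e$. The node $\tau(u)$ has some level $j\ge\theta(u)\ge i$. It lies on the link of a step-$j$ relay whose team is the label of $u$. By (2), $d(u,\tau(u))\le2R$, so the territories of $e$ and of this relay meet. Thus $e$ hears the label of $u$ at step $j$, and this label is in $Y$.

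The links of $\mathcal L^{(i)}$ have distinct pairs of labels. Therefore
$$|\mathcal L^{(i)}\cap\mathcal N(x)|\le|X|+|Y|^2\le\frac{2k^2}q+k^4=4k^3N+k^4\le k^5N.\qquad∎$$

### 5.4 Families of Slow Growth

**Lemma 5.5.** *If $R\ge\ell(\ln S+5)$, then w.h.p. the construction in the proof gives a cover of overlap $O(\log S)$ and diameter $O(kR)$ in which every link of $\mathcal L$ lies inside a cluster.*

*Proof.* Let $\Gamma=\ell(\ln S+4)$. Partition $H$ as in Lemma 3.3 with mean $\ell$, but replace each $\delta_z$ by $\min(\delta_z,\Gamma)$ and break ties by identifier. Every node is assigned to a center within distance $\Gamma$. All nodes on a shortest path to that center are assigned to it too, so the parts are clusters.

Fix a link with an endpoint $u$. Let $H'$ be the subgraph induced by $B_H(u,R)$, which has at most $S$ nodes. It contains every path of length at most $\Gamma$ that starts on the link. With probability at least $1-Se^{-\Gamma/\ell}=1-e^{-4}$, no variable in $H'$ is truncated. In that case our partition agrees, on the link, with the untruncated partition of $H'$. By Lemma 3.3, the latter keeps the link in one part with probability at least $e^{-2}$. So our partition does so with probability at least $e^{-2}-e^{-4}>1/10$.

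Take $c'=O(\log S)$ independent partitions, where $c'$ satisfies $N(9/10)^{c'}\le S^{-32}$. Let $Z$ be the set of nodes on links that are split by all of them. Then $Z$ is rare. The parts of the partitions and the patches of $Z$ form the required cover. ∎

### 5.5 One Stage

Start with the family $\mathcal L_0$ of Theorem 4.4, at depth 0. Apply the algorithm of Section 5.2 to it, and then recursively to each nonempty output family. By Lemma 5.4, the families at depth $j$ are $(R_j,N_j)$-sparse, where
$$R_{j+1}=\lceil3R_j/2\rceil,\qquad N_{j+1}=k^5N_j .$$

Let $S_j=(\ell+1)N_j$, and let $J$ be the first depth with $R_J\ge\ell(\ln S_J+5)$. We have $R_j\ge(3/2)^j\ell$ and $\ln S_j=g^{O(1)}+O(jL)$. Hence
$$J=O(\log g)=O(\sqrt L),\qquad R_J=g^{O(1)}t,\qquad\log S_J=g^{O(1)}.\tag{3}$$
At depth $J$, stop and apply Lemma 5.5 to each family. Let $\mathcal C'$ consist of $\mathcal U$ and all clusters produced in this recursion.

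**Theorem 5.6.** *W.h.p. the cover $\mathcal C'$ has range $gt$, diameter $(D+t)\log^{O(1)}n$, and overlap*
$$O((a+1)L^2)+2^{O(\sqrt L\log L)} .$$

*Proof.* The families at one depth are disjoint sets of initial links. So there are polynomially many families, and the preceding lemmas hold for all of them w.h.p.

The endpoints of a link at depth $J$ are joined by one hop. By Lemma 5.2 and downward induction, the endpoints of a link at depth $j$ are joined by at most $2(J-j)+1$ hops. By Theorem 4.4, the endpoints of any initial link are joined by at most $2J+3\le h$ hops. Thus the range is $gt$.

By Lemma 5.2, a node belongs to $(O(L^2))^j$ families at depth $j$. By (3), it belongs to $2^{O(\sqrt L\log L)}$ families in total, and each of them puts it in $g^{O(1)}$ clusters. Adding the overlap of $\mathcal U$ gives the stated bound. The diameter bound follows from Theorem 4.4, Lemmas 5.2 and 5.5, and (3). ∎

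## 6 Implementation in the Sleeping Model

A cover is *known* if every node knows the subgraph induced by each cluster that contains it. All nodes know upper bounds on the overlaps and diameters that arise, so each operation runs in a fixed block of rounds. Nodes always send everything they know. Several operations can share a block, and their awake costs then add up.

**Subroutines.** We use the following standard operations.

- **Exchange** (cf. [BM21]). Given a known cover of overlap $a$ and diameter $D$, the members of every cluster learn each other's data with $O(a)$ awake rounds and $O(D+1)$ rounds. Each cluster runs a convergecast and a broadcast on a canonical breadth-first tree. These are scheduled by depth, so a node wakes only to talk to its parent or its children.

- **Gather.** If this cover has range $t$, every node can learn its ball of radius $s$ in $G$. Repeat $h\lceil s/t\rceil$ times one round with all nodes awake, followed by one Exchange.

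- **Simulate** (cf. [BFOR24]). A sleeping algorithm on $\hat G$ can be run on $G$, with its awake complexity multiplied by $O(a+1)$ and its round complexity by $O(D+1)$. The members of a cluster all store its state, and they run an Exchange in exactly those simulated rounds in which it is awake. In the same way, an algorithm on the graph obtained by contracting disjoint known clusters can be run with awake overhead $O(1)$.

- **Sweep** ([BM21]). Given colors in $\{1,\dots,K\}$, every node can receive the results of its neighbors of smaller color before computing its own, with $O(\log K)$ awake rounds and $O(K)$ rounds. Recursively process the lower half of the current color range, wake all nodes of the range for one round, and then process the upper half. A *reverse* Sweep uses the opposite order.

We also need two published algorithms.

- **Components** ([AMP24]; see [DMP23, Lemma 6]). Suppose every connected component of a graph has at most $k$ nodes, $k$ is known, and identifiers have $O(\log n)$ bits. Then each component can construct a rooted spanning tree, with known depths, using $O(\log k)$ awake rounds and $O(k\log k\log^4n)$ rounds. A convergecast and a broadcast then make the components known.

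- **MIS** ([Gha16, RG20]). In a graph with at most $n$ nodes and maximum degree $\Delta$, an MIS can be found w.h.p. in $O(\log\Delta)+\mathrm{poly}(L)$ LOCAL rounds.

**Lemma 6.1.** *If $\mathcal C$ is known, then w.h.p. the cover $\mathcal C'$ of Theorem 5.6 can be constructed and made known with $(a+1)g^{O(1)}+2^{O(\sqrt L\log L)}$ awake rounds and $(D+t)\log^{O(1)}n$ rounds.*

*Proof.* We go through the parts of the construction.

*Merging.* We simulate Steps 1 to 4 of Section 4.1 on $\hat G$. One Sweep and one further round compute the leaders. The attachments take $O(r)$ rounds with all nodes awake.

To make the sets $\hat U_z$ known, run $O(r)$ such rounds, a reverse Sweep, a Sweep, and $O(r)$ more rounds. The first two parts carry all data of $\hat U_z$ to $z$, along the attachments and the monotone paths of Lemma 4.1. The last two carry it back. This makes $\mathcal U$ known, with $(a+1)g^{O(1)}$ awake rounds.

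*Selecting links.* After a Gather of radius $\ell$, every node knows the initial links that end at it and their labels. After an Exchange in $\mathcal U$, an endpoint of a link knows all links with the same pair of labels. The lexicographically first is kept, and another Gather informs its nodes.

*Thinning.* We process all families of one depth simultaneously. Every node knows the links through it and their families. Since $H$ is a subgraph of $G$, a Gather of radius $O(R)$ reveals the usable pairs, their territories and the bad links.

Steps 2 and 3 of Section 5.2 use $k$ blocks. In block $j$, only the territories of usable step-$j$ pairs run an Exchange. Their members thereby learn which teams are heard at step $j-1$, along with their lifetimes, and so which team the pair joins. We then repeat the blocks in reverse order and once more in forward order. This carries all data of a team to its founder and back. A node is awake $O(c)$ times for each of its families.

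A Gather of radius $O(R)$ now determines levels, attachments, labels and bands, and tells each target which paths end at it. An Exchange within the union of the territories of each team, followed by a Gather, makes the sets $U_A$ known. Links are then selected as above, using the sets $U_A$ and treating each band separately.

*Partitions and patches.* The partitions and the set $Z$ of Lemma 5.5 are determined by a Gather of radius $O(R)$.

The set $W$ of Section 5.1 is an MIS of the subgraph of $H^{14R}$ induced by $Z$, which has degree at most $S^{14}$. So one Gather of radius $O(R)\cdot(\log S+\mathrm{poly}(L))$ lets the nodes simulate the MIS algorithm locally and learn their cells. By Lemma 5.1, running Components on the contracted cells makes the patches known. This costs $O(L)$ awake rounds per family.

*Total cost.* The calls to Gather use the old cover $\mathcal C$, and they are shared by all families of one depth. There are $O(J+1)$ calls, each of radius $g^{O(1)}t$ by (3). They cost $(a+1)g^{O(1)}$ awake rounds.

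Every other operation in the recursion costs a node $g^{O(1)}$ awake rounds per family, and a node is in $2^{O(\sqrt L\log L)}$ families. Each operation takes $(D+t)\log^{O(1)}n$ rounds, since $g^{O(1)}\le\log n$. ∎

**Proof of Theorem 1.1.** *Polylogarithmic $T$.* Start with the empty cover and apply Lemma 6.1 a total of $\lceil\log T/\log g\rceil=O(\sqrt L)$ times. By Theorem 5.6, all the covers have overlap at most
$$(O(L^2))^{O(\sqrt L)}\cdot2^{O(\sqrt L\log L)}=2^{O(\sqrt L\log L)}$$
and diameter at most $(\log n)^{O(\sqrt L)}=2^{O(L^{3/2})}$. The last cover has range at least $T$, so one Gather finishes the task.

*General $T$.* We maintain a known partition of $G$ into clusters, with contracted graph $G_i$, and a number $T_i$. The invariant is that nodes at distance at most $T$ in $G$ lie in parts at distance at most $T_i$ in $G_i$. Initially $G_0=G$ and $T_0=T$.

While $T_i>k^2$, apply Lemma 3.3 to $G_i$ with $\Lambda=k^2$ and contract the parts. W.h.p. each node of $G_i$ can compute its part from its ball of radius $O(\log^3n)$. It learns this ball by the first case, simulated on $G$ with constant awake overhead. The new partition of $G$ is then known, so the overhead does not accumulate.

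W.h.p. every path of length at most $k^2$ in $G_i$ meets at most $k$ parts. We may therefore take $T_{i+1}=k\lceil T_i/k^2\rceil\le2T_i/k$. After $O(1+\log T/L)$ iterations we have $T_i\le k^2$, and one more application of the first case finishes the task. Each iteration multiplies the diameter bound by $O(\log^3n)$, so all parts have diameter $T^{O(1)}\log^{O(1)}n$ in $G$. The stated bounds follow.

To simulate a $T$-round LOCAL algorithm, each node draws its random bits in advance and treats them as input. It then computes its output from its radius-$T$ neighborhood. ∎

## 7 Applications

**Local problems.** Corollary 1.2 follows by applying Theorem 1.1 to known algorithms.

*Proof of Corollary 1.2.* Each problem has a randomized $\mathrm{poly}(\log n)$-round LOCAL algorithm. For item 1 this is shown in [GKM17], for item 2 in [LS93], and for item 4 in [PS95]. Item 3 is solved by flooding. ∎

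**Repeated executions.** Once large neighborhoods can be collected, we can construct a cover of overlap 2.

*Proof of Theorem 1.3.* Apply Lemma 3.3 to $G$ with $\Lambda=(k^2+1)T$. W.h.p. the parts have diameter $O(T\log^3n)$, and every ball of radius $\Lambda$ meets at most $k$ parts. For every pair of distinct parts at distance at most $T$, choose one canonical shortest path between them.

Every connected component of the union of these paths consists of at most $k^2$ paths. Otherwise some $k^2+1$ of them would have a connected union, which lies in a ball of radius $\Lambda$. These paths would join $k^2+1$ distinct pairs among the at most $k$ parts that meet this ball, which is impossible.

The parts and the components therefore form a cover of overlap 2 and diameter $O(T\log^3n)$. Each node can compute its clusters from its ball of radius $O(T\log^3n)$, so Theorem 1.1 makes this cover known within the stated bounds.

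Two nodes at distance at most $T$ lie either in the same part or in two parts that meet a common component. Hence three Exchanges give every node all current inputs and random bits within distance $T$. They take $O(1)$ awake rounds and $O(T\log^3n)$ rounds. ∎
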